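# How much can momentum accelerate a proximal splitting? The optimal rates between FISTA and the Halpern iteration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Momentum applied to the proximal gradient map can decrease its fixed-point residual at the rate $1/N^2$, whereas the best rate for a general nonexpansive map is $1/N$. This paper determines the optimal rate for every splitting of convex functions that satisfies the usual matrix inequality for averagedness and an irreducibility condition. The rate is $\Theta(1/N^{2-2\theta/\pi})$, where the angle $\theta\in[0,\pi/2]$ is computed from the coefficients of the splitting. It is attained by an explicit fixed-step method with momentum of fractional order, and no adaptive choice of scalar momentum coefficients improves it. In particular, for a composition of $m$ proximal maps, the optimal rate among all deterministic methods is $\Theta(1/N^{1+2/m})$, with constants independent of $m$.

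## 1 Introduction

The fast iterative shrinkage/thresholding algorithm (FISTA) [1] uses the proximal gradient map as a subroutine and changes only the points at which that map is evaluated. Kim and Fessler [2] studied all fixed-step methods of this kind through a relaxed performance estimation problem (PEP) [3]. They obtained the rate $O(1/N^{3/2})$ for the composite gradient mapping, which is the fixed-point residual of the map, and asked for the best step coefficients.

The optimal order $1/N^2$ for the residual was later reached for smooth problems [4] and for composite problems [5]. Subsequent work sharpened the constants for both the cost function and the residual [6, 7, 8].

Momentum and Anderson-type extrapolation are also applied to many other maps, such as a sweep of cyclic projections, an epoch of an incremental (ordered-subsets) gradient method, or a Douglas–Rachford step. For any nonexpansive map, the Halpern iteration has residual $O(1/N)$ [9, 10], and this is optimal if nothing else is known about the map [11]. To my knowledge, no published bound improves this exponent for a composition of three proximal maps.

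The usual proofs of acceleration do not apply to such a composition, because its fixed points need not minimize any cost function [12]. For projections onto linear subspaces, the spectrum of the product lies in a Stolz domain, and the plain iteration has residual $O(1/N)$ [13].

This paper finds the best possible rate for a general class of splittings. The answer depends on a single angle. The proximal gradient map and the Douglas–Rachford map are the two extreme cases, and every exponent between 1 and 2 occurs.

Sec. 2 describes the problem and states the results. Sec. 3 constructs the method and proves its worst-case bound. Sec. 4 proves the matching lower bounds. Sec. 5 applies the results to familiar splittings, and Sec. 6 concludes.

## 2 Problem, methods, and contribution

Let $f_1,\dots,f_m:\mathbb R^d\to\mathbb R\cup\{+\infty\}$ be proper, closed and convex, with $m\ge2$. A *splitting* is a pair of matrices $A\in\mathbb R^{m\times m}$ and $B\in\mathbb R^{m\times r}$, which act blockwise on tuples of vectors in $\mathbb R^d$. For $y\in(\mathbb R^d)^r$, define $x,u\in(\mathbb R^d)^m$, the residual $G$ and the map $T$ by

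$$
x=By-Au,\qquad u_i\in\partial f_i(x_i),\qquad G(y)=B^\top u,\qquad T(y)=y-G(y). \tag{2.1}
$$

Matrix descriptions of this kind are standard for frugal splittings [14, 15]. We make the following assumptions.

- **(A1)** $A$ is lower triangular with positive diagonal, and $B$ has full column rank.
- **(A2)** $A+A^\top\succeq2\sigma BB^\top$ for some $\sigma>0$.
- **(A3)** The only diagonal matrices that map $\operatorname{range}B$ into itself are multiples of $I$.

By (A1), the system (2.1) has a unique solution, computed with one proximal step per function:

$$
x_i=\operatorname{prox}_{A_{ii}f_i}\Big((By)_i-\sum_{j<i}A_{ij}u_j\Big).
$$

Assumption (A2) and the monotonicity of $\partial f_i$ give

$$
\langle G(y)-G(y'),y-y'\rangle\ge\sigma\|G(y)-G(y')\|^2, \tag{2.2}
$$

so $I-2\sigma G$ is nonexpansive. Assumption (A3) is an irreducibility condition needed for the lower bounds. It implies that $B$ has no zero row and that $\ker B^\top\neq\{0\}$. For $r=1$ it just says that $B$ has no zero entry.

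We assume that $G(y_*)=0$ for some $y_*$ with $\|y_0-y_*\|\le R$, where $y_0$ is the initial point. We measure accuracy by $\|G(y)\|$ and by the gap

$$
\Delta(y):=\langle G(y),y-y_*\rangle .
$$

The main example is the *cyclic splitting*. Here $r=1$, $B=\mathbf 1$, and $A_{ij}=1$ for $j\le i$, so that

$$
T=\operatorname{prox}_{f_m}\circ\cdots\circ\operatorname{prox}_{f_1}. \tag{2.3}
$$

If $y_*$ minimizes every $f_i$, then $\Delta(y)\ge\sum_i\big(f_i(x_i)-f_i(y_*)+\frac12\|u_i\|^2\big)$.

For a convex $f$ with $L$-Lipschitz gradient, $I-\nabla f/L$ is itself a proximal map [16]. Hence (2.3) includes incremental gradient epochs, and for $m=2$ it includes the proximal gradient map of $F=f+\phi$. In that case $LG$ is the composite gradient mapping, and $F(T(y))-F(y_*)\le L\Delta(y)$ by [1, Lemma 2.3]. Our two criteria thus cover the two criteria of [2].

We consider three classes of methods that evaluate $G$ at $N$ points and return a point $y_N$.

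- A *span method* generates
$$
y_k=y_0-\sum_{j<k}h_{k,j}G(y_j),\qquad k=1,\dots,N, \tag{2.4}
$$
with real coefficients chosen in any way, possibly at random or with full knowledge of the functions. Restarted momentum and Anderson acceleration are examples.
- A *fixed-step method* is a span method whose coefficients depend only on $A$, $B$ and $N$.
- A *deterministic method* chooses its queries and its output as arbitrary functions of $y_0$ and the earlier values of $G$.

Call a splitting *definite* if $A+A^\top\succ0$. Define its angle by

$$
\theta:=\begin{cases}\max\{|\arg v^*Av|:\ v\in\mathbb C^m\setminus\{0\},\ B^\top v=0\},&\text{if it is definite},\\ \pi/2,&\text{otherwise},\end{cases} \tag{2.5}
$$

and put

$$
\alpha:=1-\frac{2\theta}{\pi},\qquad p:=1+\alpha=2-\frac{2\theta}{\pi}.
$$

A definite splitting has $\theta<\pi/2$.

**Theorem 1.** *Under (A1)–(A3), there are constants $c_1,c_2>0$, depending only on the splitting, such that the following hold for every $N\ge1$ and $R>0$.*

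*(a) There is a fixed-step method that satisfies $\|G(y_N)\|\le c_2R/N^p$ for all $d$ and all $f_1,\dots,f_m$.*

*(b) There is an instance on which every span method has $\|G(y_N)\|\ge c_1R/N^p$. If $r=1$, then every deterministic method has an instance on which this lower bound holds. In both cases the $f_i$ can be taken to be indicator functions of affine subspaces.*

*For a definite splitting, (a) and (b) also hold for $\Delta(y_N)$, with $R^2$ in place of $R$ and the same method in (a).*

Thus FISTA's exponent 2 is attainable exactly when the splitting is definite and the bilinear form of $A$ is symmetric on $\ker B^\top$. The Halpern exponent 1 can be improved exactly when the splitting is definite.

For the cyclic splitting, Appendix C shows that $\theta=\pi/2-\pi/m$. In this case the constants are absolute.

**Theorem 2.** *For the map (2.3), let $\mathcal R_m(N)$ be the infimum over deterministic methods of the worst-case value of $\|G(y_N)\|/R$ over all dimensions and instances. For all $m\ge2$ and $N\ge1$,*

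$$
\frac{1}{15\,(N+1)^{1+2/m}}\ \le\ \mathcal R_m(N)\ \le\ 8\left(\frac{4\cdot10^4}{N+1}\right)^{1+2/m}.
$$

## 3 Relaxation and construction of a fixed-step method

Until the proof of Theorem 1(a), we assume that the splitting is definite, so $0<\alpha\le1$. Then $B^\top A^{-1}B$ has a positive definite symmetric part. Set

$$
Z:=(B^\top A^{-1}B)^{-1},\qquad J:=A^{-1}BZ,\qquad \gamma:=\frac\sigma2,\qquad \beta:=\frac{\|Z\|^2}{2\sigma},\qquad c:=\beta-\gamma .
$$

We have $B^\top J=I$ and $AJ=BZ$. Therefore $\langle g,Zg\rangle=\langle Jg,AJg\rangle\ge\sigma\|g\|^2$, which gives $c\ge0$.

### 3.1 Relaxation by a fractional multiplier

As in a relaxed PEP, we replace the functional constraints by an inequality that involves only quantities observed by the method. Fix $\varepsilon>0$ and define the power series

$$
K(\zeta)=(1-\zeta)^{-\alpha}=\sum_{j\ge0}K_j\zeta^j,\qquad M(\zeta)=\frac1{1+\varepsilon K(\zeta)}=1-\sum_{j\ge0}\rho_j\zeta^j .
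$$

They act on sequences by convolution; for example, $(Kw)_k=\sum_{j=0}^kK_{k-j}w_j$. Note that $K_j\ge0$. Products of sequences are termwise, and unmarked sums run over $k=0,\dots,N-1$.

**Lemma 3.** *We have $\rho_j\ge0$, $\sum_{j\ge0}\rho_j=1$ and $\rho_0=\varepsilon/(1+\varepsilon)$. If $0<\mu_0\le\dots\le\mu_{N-1}$, then*

$$
\sum\mu_k^{-1}\langle(Kw)_k,Aw_k\rangle\ge0\quad\text{whenever }B^\top w_k=0\text{ for all }k, \tag{3.1}
$$

$$
\sum\mu_k^{-1}\langle(Ke)_k,e_k\rangle\ge0\quad\text{for every sequence }e. \tag{3.2}
$$

*Proof.* Write $(1-\zeta)^\alpha=1-S(\zeta)$. The series $S$ has nonnegative coefficients, with $S(0)=0$ and $S(1)=1$. The claims about $\rho_j$ follow from $1-M=\varepsilon/(1+\varepsilon-S)$.

Since $1/\mu_k$ is nonincreasing, summation by parts reduces (3.1) to unweighted sums over $k<n$, for each $n\le N$. Each coordinate of $\mathbb R^d$ can be treated separately.

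Put $W(\varphi)=\sum_{k<n}w_ke^{ik\varphi}$, and replace $K_j$ by $s^jK_j$ with $0<s<1$. By Parseval's identity, the sum becomes

$$
\frac1{2\pi}\int_0^{2\pi}\operatorname{Re}\Big[\overline{K(se^{i\varphi})}\;W(\varphi)^*AW(\varphi)\Big]d\varphi .
$$

The first factor has argument at most $\alpha\pi/2=\pi/2-\theta$ in absolute value. The second is zero or has argument at most $\theta$ in absolute value, because $B^\top W=0$. The integrand is therefore nonnegative, and we let $s\to1$. The same argument with $I$ in place of $A$ proves (3.2). ∎

**Lemma 4.** *Let $y_0,\dots,y_N$ be any points, and put $G_k=G(y_k)$ and $z_k=y_k-\beta G_k$. If $0<\mu_0\le\dots\le\mu_{N-1}$, then*

$$
\sum\big\langle G_k-G_N,\ \big(M(\mu(z-z_N))\big)_k\big\rangle+c\sum\mu_k\|G_k-G_N\|^2\ \ge\ 0 . \tag{3.3}
$$

*Proof.* Let $x_k,u_k\in(\mathbb R^d)^m$ solve (2.1) at $y_k$. A hat denotes the difference from index $N$; for example, $\hat x_k=x_k-x_N$.

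*Step 1: convexity.* Define

$$
D_k=\sum_{i=1}^m\big(f_i(x_{k,i})-f_i(x_{N,i})\big)-\langle u_N,\hat x_k\rangle\ge0 .
$$

The subgradient inequality gives $\langle\hat u_k,\hat x_k\rangle\ge D_k$ and $\langle\hat u_k,\hat x_k-\hat x_j\rangle\ge D_k-D_j$. By Lemma 3 and the monotonicity of $\mu$, all coefficients in

$$
(M(\mu\hat x))_k=(M\mu)_k\,\hat x_k+\sum_{j<k}\rho_{k-j}\mu_j(\hat x_k-\hat x_j)
$$

are nonnegative. Hence

$$
\sum\langle\hat u_k,(M(\mu\hat x))_k\rangle\ge\sum(M(\mu D))_k=\sum\mu_kD_k\Big(1-\sum_{j<N-k}\rho_j\Big)\ge0. \tag{3.4}
$$

*Step 2: elimination of the unobserved variables.* Put $v_k=\hat u_k-J\hat G_k$ and $w=M(\mu v)$. Then

$$
B^\top w_k=0,\qquad \mu v=w+\varepsilon Kw,\qquad \hat x_k=B(\hat y_k-Z\hat G_k)-Av_k .
$$

Let $\tilde u_k=w_k/\mu_k+J\hat G_k$, so that $B^\top\tilde u_k=\hat G_k$ and $Aw_k=\mu_k(A\tilde u_k-BZ\hat G_k)$. Using (3.4), (3.1) and (A2), in this order,

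$$
\begin{aligned}
\sum\big\langle\hat G_k,(M(\mu(\hat y-Z\hat G)))_k\big\rangle
&\ge\sum\langle v_k+J\hat G_k,Aw_k\rangle\\
&\ge\sum\langle\tilde u_k,Aw_k\rangle\\
&\ge\sum\mu_k\big(\sigma\|\hat G_k\|^2-\langle\hat G_k,Z\hat G_k\rangle\big).
\end{aligned}
$$

With $e=M(\mu\hat G)$ and $\eta=\mu\hat G-e$, this reads

$$
\sum\langle\hat G_k,(M(\mu\hat y))_k\rangle\ge\sigma\sum\mu_k\|\hat G_k\|^2-\sum\langle\hat G_k,Z\eta_k\rangle. \tag{3.5}
$$

*Step 3: replacing $Z$ by a scalar.* Since $\eta=\varepsilon Ke$, inequality (3.2) gives

$$
\sum\langle\hat G_k,\eta_k\rangle=\sum\mu_k^{-1}\langle e_k+\eta_k,\eta_k\rangle\ge\sum\mu_k^{-1}\|\eta_k\|^2 .
$$

Young's inequality and $\beta=\|Z\|^2/(4\gamma)$ then yield

$$
\sum\langle\hat G_k,Z\eta_k\rangle\le\gamma\sum\mu_k\|\hat G_k\|^2+\beta\sum\langle\hat G_k,\eta_k\rangle .
$$

Insert this into (3.5) and substitute $\eta=\mu\hat G-M(\mu\hat G)$ to obtain (3.3). ∎

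### 3.2 The fractional-momentum method

Given $0<a_0<\dots<a_N=1$, define

$$
t_k=a_{k+1}-a_k,\qquad \mu=t+\varepsilon Kt,\qquad H_k=\frac1{a_k}\Big(\beta-c\sum_{j=k}^{N-1}\mu_j\Big),\qquad h_k=H_k-H_{k+1}. \tag{3.6}
$$

We call $(\varepsilon,a)$ *admissible* if $t$ is nondecreasing and

$$
\varepsilon\le\frac\gamma{2\beta},\qquad \delta:=\sum(\mu_k-t_k)\le\frac\gamma{5\beta},\qquad \frac{t_k^2}{a_ka_{k+1}}\le\frac{\mu_k}2\quad(0\le k<N). \tag{3.7}
$$

In that case $\mu$ is also nondecreasing.

> **Algorithm FMM (fractional-momentum method)**
>
> Input: $y_0$ and an admissible pair $(\varepsilon,a)$. Set $q_0=y_0$ and $s_0=0$.
>
> For $k=0,\dots,N-1$:
> $$
> \begin{aligned}
> y_k&=\frac{1+\varepsilon}{\mu_k}\Big(\sum_{j<k}\rho_{k-j}\mu_jz_j+t_kq_k-h_ks_k\Big),\\
> z_k&=y_k-\beta G(y_k),\\
> q_{k+1}&=q_k-h_kG(y_k),\\
> s_{k+1}&=s_k+t_kG(y_k).
> \end{aligned}
> $$
> Output: $y_N=q_N$.

Because $M\mu=t$, the coefficients of the $z_j$ and of $q_k$ in the first line sum to one. That line therefore returns $y_0$ for $k=0$, and FMM has the form (2.4).

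**Theorem 5.** *For every admissible pair, FMM satisfies*

$$
\|G(y_N)\|\le\frac{4a_0R}{\sigma},\qquad \Delta(y_N)\le\frac{2a_0R^2}{\sigma}.
$$

*Proof.* Write $G_k=G(y_k)$, $g=G_N$ and $z_N=y_N-\beta g$. Put

$$
X_k=t_kq_{k+1}-h_ks_k,\qquad \ell_k=(\gamma-\rho_0\beta)\mu_k-t_kh_k .
$$

The update of $y_k$ is equivalent to

$$
(M(\mu z))_k=X_k-(c\mu_k+\ell_k)G_k . \tag{3.8}
$$

*Step 1: bounds on $\ell_k$.* Let $E_k=a_k(H_k-c)$. By (3.6), $E_N=\gamma$ and $E_{k+1}-E_k=c(\mu_k-t_k)\ge0$. Thus $0<\gamma-c\delta\le E_k\le\gamma$. Moreover,

$$
t_kh_k=E_k\frac{t_k^2}{a_ka_{k+1}}-\frac{t_k}{a_{k+1}}\,c(\mu_k-t_k).
$$

By (3.7), it follows that $-c(\mu_k-t_k)\le t_kh_k\le\gamma\mu_k/2$. Since $\rho_0\beta\le\gamma/2$ and $\sum\mu_k=1-a_0+\delta$, we obtain

$$
\ell_k\ge0,\qquad \sum\ell_k\le\gamma(1-a_0)+\beta\delta . \tag{3.9}
$$

*Step 2: two telescoping sums.* The updates of $q$ and $s$ give

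$$
\langle G_k,X_k\rangle=\langle s_{k+1},q_{k+1}\rangle-\langle s_k,q_k\rangle .
$$

Since $H_{k+1}t_k-a_kh_k=a_{k+1}H_{k+1}-a_kH_k=c\mu_k$, they also give

$$
X_k+c\mu_kG_k=(a_{k+1}q_{k+1}+H_{k+1}s_{k+1})-(a_kq_k+H_ks_k).
$$

Therefore

$$
\sum\langle G_k,X_k\rangle=\langle s_N,y_N\rangle,\qquad \sum(X_k+c\mu_kG_k)=y_N+\beta s_N-a_0y_0 . \tag{3.10}
$$

*Step 3: the bound.* Substitute (3.8) and $M\mu=t$ into (3.3). Using $-\langle G_k-g,G_k\rangle\le\|g\|^2/4$ and (3.10),

$$
\begin{aligned}
0&\le\sum\langle G_k-g,\ X_k-c\mu_kg-t_kz_N\rangle+\tfrac14\|g\|^2\sum\ell_k\\
&=\langle s_N,y_N\rangle-\langle g,\ y_N+\beta s_N-a_0y_0\rangle+c(1-a_0+\delta)\|g\|^2\\
&\qquad-\langle s_N-(1-a_0)g,\ y_N-\beta g\rangle+\tfrac14\|g\|^2\sum\ell_k\\
&=a_0\langle g,y_0-y_N\rangle-\Big((1-a_0)\gamma-c\delta-\tfrac14\sum\ell_k\Big)\|g\|^2 .
\end{aligned}
$$

By (3.9) and (3.7), the last bracket is at least

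$$
\tfrac34(1-a_0)\gamma-\tfrac54\beta\delta\ \ge\ \big(\tfrac12-\tfrac34a_0\big)\gamma .
$$

Also $\Delta(y_N)\ge2\gamma\|g\|^2$ by (2.2). Hence

$$
a_0R\|g\|\ \ge\ a_0\langle g,y_0-y_N\rangle+a_0\Delta(y_N)\ \ge\ \frac\gamma2\|g\|^2+\frac58a_0\Delta(y_N).
$$

This gives $\|g\|\le2a_0R/\gamma$. Maximizing $a_0R\|g\|-\frac\gamma2\|g\|^2$ over $\|g\|$ gives $\Delta(y_N)\le4a_0R^2/(5\gamma)$. ∎

### 3.3 Choosing the step coefficients

It remains to make $a_0$ small.

**Lemma 6.** *Let $b=5000\beta/\gamma$ and $\bar N=N+b$. The choice*

$$
\varepsilon=200\,b^{-p},\qquad a_k=\left(\frac{\bar N^2-N^2}{\bar N^2-k^2}\right)^{p}
$$

*is admissible, and $a_0\le(2b/(N+1))^p$.*

*Proof.* See Appendix A. ∎

*Proof of Theorem 1(a) and of the upper bound in Theorem 2.* For a definite splitting, combine Theorem 5 and Lemma 6.

For any other splitting, $p=1$, and we use the following result [9]. If $S$ is nonexpansive with fixed point $y_*$, then the iteration $y_{k+1}=\frac1{k+2}y_0+\frac{k+1}{k+2}S(y_k)$ satisfies $\|y_N-S(y_N)\|\le2\|y_0-y_*\|/(N+1)$. Taking $S=I-2\sigma G$ gives $\|G(y_N)\|\le R/(\sigma(N+1))$.

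For the cyclic splitting, we may take $\sigma=1/2$. Since $A^{-1}\mathbf 1=(1,0,\dots,0)^\top$, we have $Z=1$. Thus $\beta=1$, $\gamma=1/4$ and $b=2\cdot10^4$, which gives the stated constant. ∎

### 3.4 Related work of FMM

Inequality (3.4) is a weighted Zames–Falb inequality [17]; such inequalities were brought to the analysis of first-order methods in [18]. Adding arguments as in Lemma 3 is the principle behind small phase theorems in control [19]. Comparing every iterate with the last one comes from OGM-G [4] and the dual Halpern method [20]. The last condition in (3.7) plays the role of the condition $t_i^2\le T_i$ in the generalized FISTA of [2].

The point of Lemma 4 is that the multiplier only has to accommodate the angle of $A$ on the unobserved subspace $\ker B^\top$. This differs from the sector angle of $G$ itself. For example, a product of two projections can have a nonreal numerical range [21], although $\theta=0$.

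## 4 Worst-case instances and lower bounds

We identify $\mathbb C^n$ with $\mathbb R^{2n}$. If each $f_i$ is the indicator function of a complex subspace $S_i\subset\mathbb C^n$, then $u_i\in\partial f_i(x_i)$ means $x_i\in S_i$ and $u_i\perp S_i$. In this case $G$ is complex-linear. Let $\Sigma$ be the set of all eigenvalues of all such maps $G$. It is closed under complex conjugation.

### 4.1 Reduction to a polynomial inequality

The following reduction uses the approach of Nemirovsky [22].

**Lemma 7.** *Let $\Lambda\subset\Sigma$ be compact, and let $n\ge N+1$. Suppose that*

$$
|Q'(0)|\le C_n\max_\Lambda|Q| \tag{4.1}
$$

*for all complex polynomials $Q$ of degree at most $n$ with $Q(0)=0$. Then there is an instance on which every span method has $\|G(y_N)\|\ge R/C_n$.*

*If also $n\ge2N+1$ and $\operatorname{Re}\lambda\ge c_0|\lambda|$ on $\Lambda$ for some $c_0>0$, then $\Delta(y_N)\ge c_0R^2/C_n$ on that instance.*

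*If $r=1$, every deterministic method has an instance on which the same bounds hold.*

*Proof.* The convex hull of the functionals $Q\mapsto e^{i\varphi}Q(\lambda)$, with $\lambda\in\Lambda$ and $\varphi\in\mathbb R$, is compact. By (4.1) and separation, it contains $Q\mapsto Q'(0)/C_n$. Hence there are finitely many $\lambda_j\in\Lambda$ and weights $\nu_j\ge0$ with sum one such that

$$
|Q'(0)|\le C_n\sum_j\nu_j|Q(\lambda_j)|\quad\text{for all such }Q. \tag{4.2}
$$

For each $j$, take an instance with a unit eigenvector $e_j$ for $\lambda_j$. Form their direct sum, with $y_*=0$ and $y_0=e:=R\bigoplus_j\sqrt{\nu_j}\,e_j$.

A span method returns $y_N=P(G)e$, where $P$ is a real polynomial of degree at most $N$ with $P(0)=1$. Therefore

$$
\|G(y_N)\|^2=R^2\sum_j\nu_j|\lambda_jP(\lambda_j)|^2,\qquad \Delta(y_N)=R^2\sum_j\nu_j\operatorname{Re}(\lambda_j)\,|P(\lambda_j)|^2 .
$$

The first bound follows from (4.2) with $Q=\lambda P$ and the Cauchy–Schwarz inequality. The second follows from (4.2) with $Q=\lambda P^2$.

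Now let $r=1$, and let $\mathcal E$ be the real space underlying this instance. Translate the functions so that the initial point is $0$ and the residual is $\tilde G(y)=G(y+e)$. The real subspaces $V_k=\operatorname{span}\{Ge,\dots,G^ke\}$, with $V_0=\{0\}$, satisfy $\tilde G(V_k)\subset V_{k+1}$. The bounds just proved hold at every point of $V_N$.

Take $d\ge\dim\mathcal E+N+1$. For an isometry $U:\mathcal E\to\mathbb R^d$, composing the functions with $U^\top$ gives the residual $U\tilde G(U^\top y)$. We construct $U$ while the method runs.

Suppose that $U$ is defined on $V_k$ when query number $k$, say $\tilde y_k$, is made, for $k=0,\dots,N-1$. Let $\xi_k\in V_k$ be such that $U\xi_k$ is the projection of $\tilde y_k$ onto $UV_k$. Extend $U$ to $V_{k+1}$, mapping the new direction, if any, orthogonally to all queries so far. Answer with $U\tilde G(\xi_k)$.

After the output $\tilde y_N$ is produced, extend $U$ to $\mathcal E$ with $UV_N^\perp$ orthogonal to $\tilde y_0,\dots,\tilde y_N$. Then $U^\top\tilde y_k=\xi_k$ for $k<N$, so every answer was correct. Also $U^\top\tilde y_N\in V_N$, so the bounds apply to the output. ∎

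### 4.2 Eigenvalues of a general splitting

**Lemma 8.** *There is a continuous curve $\lambda:[0,t_0]\to\Sigma$ with $\lambda(0)=0$ and $\lambda(t)\ne0$ for $t>0$, such that*

$$
|\arg\lambda(t)|=\theta+O(|\lambda(t)|^{1/3})\quad\text{as }t\to0 .
$$

*Proof.* We first show that, for small $v\in\mathbb C^m$ with $B^\top v=0$, the set $\Sigma$ contains a point

$$
\lambda_v=\tfrac1r\,\overline{v^*Av}+O(\|v\|^4) \tag{4.3}
$$

that depends continuously on $v$. For $U\in\mathbb C^{m\times r}$ and $\lambda\in\mathbb C$, define

$$
\Psi(U,\lambda)=\Big(B^\top U-\lambda I_r,\ \operatorname{diag}\big(U(B-AU)^*\big)\Big)\in\mathbb C^{r\times r}\times\mathbb C^m .
$$

The derivative of $\Psi$ at zero is the complex-linear map $(U,\lambda)\mapsto(B^\top U-\lambda I_r,\operatorname{diag}(UB^\top))$.

This derivative is onto. Indeed, a functional that annihilates its range is given by a matrix $Y$ and a diagonal matrix $D$ with $BY+DB=0$ and $\operatorname{tr}Y=0$. Applying (A3) to the real and imaginary parts of $D$ gives $D=sI$. Then $Y=-sI$ by (A1), and the trace condition gives $s=0$.

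By the implicit function theorem, there is a continuous solution $(U,\lambda_v)=O(\|v\|^2)$ of

$$
\Psi(U,\lambda_v)=\big(0,\ \operatorname{diag}(v(Av)^*)\big). \tag{4.4}
$$

Regard the rows of

$$
y=[\,I_r\ \ 0\,],\qquad u=[\,U\ \ v\,],\qquad x=By-Au=[\,B-AU\ \ \ {-Av}\,]
$$

as vectors in $\mathbb C^{r+1}$. Equation (4.4) says that $B^\top u=\lambda_vy$ and that $x_i\perp u_i$ for each $i$. Taking $S_i=u_i^\perp$ gives $G(y)=\lambda_vy$. Summing the second component of (4.4), and using $\operatorname{tr}(UB^\top)=r\lambda_v$, gives (4.3).

*Case 1: the splitting is definite.* Let $v_0$ attain the maximum in (2.5), and use (4.3) with $v=tv_0$.

In the remaining cases there is a real $v_0\neq0$ with $Av_0=-A^\top v_0$. By (A2), $B^\top v_0=0$.

*Case 2: $Av_0\notin\operatorname{range}B$.* Choose a real $v_1\in\ker B^\top$ with $v_1^\top Av_0\ne0$. For $v=t(v_0+itv_1)$, formula (4.3) gives

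$$
\lambda(t)=2it^3\,v_1^\top Av_0+O(t^4),
$$

which has the required argument.

*Case 3: $Av_0=B\bar y$ for some $\bar y$.* Choose $j$ with $(v_0)_j\ne0$. Let $\Xi$ be the diagonal matrix whose only nonzero entry is $\Xi_{jj}=1$, and take

$$
S_i=\{(x',x'')\in\mathbb C^2:\ x'+t\,\Xi_{ii}x''=0\}.
$$

Solving (2.1) shows that $G$ has the $2r\times2r$ matrix

$$
\begin{bmatrix}B^\top\\ tB^\top\Xi\end{bmatrix}(A+t^2\Xi A\Xi)^{-1}\begin{bmatrix}B&t\,\Xi B\end{bmatrix}
=\begin{bmatrix}B^\top A^{-1}B&0\\0&0\end{bmatrix}
+t\begin{bmatrix}0&B^\top A^{-1}\Xi B\\ B^\top\Xi A^{-1}B&0\end{bmatrix}+O(t^2).
$$

Let $\mathcal Y=\ker(B^\top A^{-1}B)\subset\mathbb R^r$. For $y\in\mathcal Y$, the vector $v=A^{-1}By$ satisfies $v^\top Av=0$. Since $A+A^\top\succeq0$, this gives $A^\top v=-Av$, that is,

$$
A^{-\top}By=-A^{-1}By .
$$

This identity has two consequences. First, the leading matrix and its transpose have the same kernel $\mathcal Y\times\mathbb R^r$. Thus zero is a semisimple eigenvalue with an orthogonal eigenprojection. Second, the compression of the first-order term to this kernel is skew-symmetric.

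The compression is nonzero, because $\bar y\in\mathcal Y$ and $B^\top\Xi A^{-1}B\bar y=B^\top\Xi v_0\ne0$. It therefore has an eigenvalue $is$ with $s\neq0$ real.

By the reduction process for a semisimple eigenvalue [23, Sec. II.2.3], the eigenvalues of $G$ that tend to zero are $t$ times the eigenvalues of an $O(t)$ perturbation of this compression. Since the compression is normal, there is a continuous branch $\lambda(t)=ist+O(t^2)$. ∎

The next lemma is a version of Szegő's Markov inequality at a corner [24].

**Lemma 9.** *Let $\Lambda$ be the union of a curve as in Lemma 8 and its complex conjugate. Then (4.1) holds with $C_n=Cn^p$, where $C$ does not depend on $n$.*

*Proof.* See Appendix B. ∎

*Proof of Theorem 1(b).* Apply Lemmas 7–9 with $n=2N+1$. For a definite splitting, first shorten the curve so that it lies in a sector of half-angle less than $\pi/2$. Lemma 7 then gives the bound on $\Delta$ as well. ∎

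### 4.3 Absolute constants for the cyclic splitting

*Proof of the lower bound in Theorem 2.* Let $\mathcal P_m$ be the convex hull of the $m$th roots of unity. We use a known construction for products of rank-one projections [25].

Let $D$ be the diagonal matrix of these roots. For $w\in\mathcal P_m$, choose a unit vector $e$ with $e^*De=w$, and take $S_i=\mathbb C\,D^{-i}e$. Then $T(e)=w^me$, so $1-w^m\in\Sigma$.

We claim that $\Sigma$ contains the lens

$$
\Lambda=\{0,1\}\cup\{\lambda:\ |\arg(1/\lambda-1)|\le\theta\},\qquad \theta=\pi/2-\pi/m .
$$

Let $\lambda\in\Lambda$ and $\zeta=1-\lambda$. If $\zeta$ is real, then $\zeta\in[0,1]$ and $\zeta^{1/m}\in\mathcal P_m$. Otherwise, by symmetry, assume that $\varphi=\arg\zeta>0$.

The triangle with vertices $0,1,\zeta$ has angle $\varphi$ at $0$ and angle at most $\theta-\varphi$ at $1$. The law of sines gives the first inequality below, and the other two follow from the tangent line of the concave function $\log\cos$ at $\pi/m$:

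$$
|\zeta|\le\frac{\cos(\pi/m+\varphi)}{\cos(\pi/m)}\le e^{-\varphi\tan(\pi/m)}\le\left(\frac{\cos(\pi/m)}{\cos((\pi-\varphi)/m)}\right)^m .
$$

This says that $|\zeta|^{1/m}e^{i\varphi/m}\in\mathcal P_m$, which proves the claim.

The map $\lambda=1/(1-\xi^p)$ takes the half-plane $\operatorname{Re}\xi>0$ conformally onto the complement of $\Lambda$ in the Riemann sphere, and takes $\xi=1$ to $\infty$. Suppose that $Q$ has degree at most $n$ and $|Q|\le1$ on $\Lambda$. The maximum principle gives

$$
|Q(\lambda)|\le\left|\frac{\xi+1}{\xi-1}\right|^n\quad\text{for }\lambda\notin\Lambda .
$$

On the circle $|\lambda|=1/(1+(2n)^p)$, points outside $\Lambda$ have $|\xi|\ge2n$. Hence $|Q|\le\big(\frac{2n+1}{2n-1}\big)^n\le3$ on the whole circle. Cauchy's estimate gives

$$
|Q'(0)|\le3\big(1+(2n)^p\big)\le15n^p .
$$

Lemma 7 with $n=N+1$ completes the proof. ∎

## 5 Discussion

### 5.1 Summary of the optimal worst-case rates

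Table 1 applies Theorem 1 to several familiar maps. Their matrices are given in Appendix C.

| Map $T$ | Angle $\theta$ | Optimal residual ($\times R$) |
|---|---|---|
| Proximal gradient step, or two proximal maps | $0$ | $N^{-2}$ |
| Average of $m$ proximal maps | $0$ | $N^{-2}$ |
| Composition of three proximal maps | $\pi/6$ | $N^{-5/3}$ |
| Composition of $m$ proximal maps or projections | $\pi/2-\pi/m$ | $N^{-1-2/m}$ |
| The same with relaxation $\omega\in(0,2)$, or an incremental gradient epoch with step $\omega/L$ | $\arctan\big(\frac{\omega}{2-\omega}\cot\frac\pi m\big)$ | $N^{-2+2\theta/\pi}$ |
| Douglas–Rachford, or Davis–Yin with step $1/L$ | $\pi/2$ | $N^{-1}$ |
| Ryu and Malitsky–Tam splittings | $\pi/2$ | $N^{-1}$ |

*Table 1. Optimal rates up to constant factors. The last row is optimal among span methods, and the other rows among all deterministic methods. The rate in the first two rows and the upper bound in the last two were already known.*

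For any fixed $m\ge3$, the exponent in the fifth row takes every value in $(1,2)$ as $\omega$ ranges over $(0,2)$.

### 5.2 Linear convergence under an error bound

Suppose that $\operatorname{dist}(y,\operatorname{Fix}T)\le\kappa\|G(y)\|$ for all $y$, with $\kappa\ge1$ known. By Theorem 1(a), a run of $\lceil(2c_2\kappa)^{1/p}\rceil$ iterations halves the distance to $\operatorname{Fix}T$.

Restarting therefore reduces this distance by a factor $\epsilon$ in $O(\kappa^{1/p}\log(1/\epsilon))$ evaluations. For $m$ cyclic proximal steps, this is $O(\kappa^{m/(m+2)}\log(1/\epsilon))$ sweeps. The functions need not have a common minimizer.

### 5.3 Scope of the bounds

As in [2], the methods considered here use $T$ as a subroutine. The lower bounds do not cover methods that call the individual proximal maps separately or change their step sizes. The lower bounds also allow the dimension to grow with $N$.

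FMM requires $N$ in advance and, as written, stores all earlier $z_j$. The constants in Lemma 6 are large and have not been optimized. That choice establishes the optimal order, but its bound improves on the Halpern bound only for very large $N$.

## 6 Conclusion

Under (A1)–(A3), the best rate that momentum can give a splitting is $\Theta(1/N^{2-2\theta/\pi})$, with $\theta$ defined in (2.5). Indicator functions of affine subspaces already give the worst case. For a composition of $m$ proximal maps the exponent is $1+2/m$, which equals FISTA's exponent at $m=2$ and tends to the Halpern exponent as $m\to\infty$.

The exact leading constants remain open. It is also open whether bounded memory suffices when $1<p<2$, and whether matrix-valued momentum can do better when $r>1$.

## Appendix A. Proof of Lemma 6

Put $D=\bar N^2-N^2=b(\bar N+N)$ and $a(x)=\big(D/(\bar N^2-x^2)\big)^p$ for $0\le x\le N$. The derivative

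$$
a'(x)=2pD^px(\bar N^2-x^2)^{-p-1}
$$

is increasing, so $t_k$ is positive and increasing. Since $b\bar N\le D\le2b\bar N$, we have $a_0\le(2b/\bar N)^p\le(2b/(N+1))^p$. Also $b\ge5000$ and $\varepsilon\le200/b\le\gamma/(2\beta)$.

**The last condition of (3.7).** We need $1/a_k-1/a_{k+1}\le\mu_k/(2t_k)$. The left side satisfies

$$
\frac1{a_k}-\frac1{a_{k+1}}=\int_k^{k+1}\frac{2px(\bar N^2-x^2)^\alpha}{D^p}\,dx\le\frac{p(2k+1)(\bar N^2-k^2)^\alpha}{(b\bar N)^p}. \tag{A.1}
$$

For $k=0$, this is at most $2/b\le1/2\le\mu_0/(2t_0)$.

For $k\ge1$, define $n_k=k(\bar N-k)/(\bar N+3k)\le k$. The right side of (A.1) is at most

$$
3p\,b^{-p}\Big(\frac k{\bar N}\Big)^{1-\alpha}\Big(\frac{k(\bar N^2-k^2)}{\bar N^2}\Big)^\alpha\le3p\,b^{-p}(8n_k)^\alpha\le48\,b^{-p}n_k^\alpha. \tag{A.2}
$$

For $x\in[k,k+1]$ and $0\le j\le k$, we have $\bar N-x\ge\frac34(\bar N-k)$, and hence

$$
\frac{a'(x-j)}{a'(x)}\ge\Big(1-\frac jk\Big)\Big(1+\frac j{\bar N-x}\Big)^{-3}\ge1-\frac jk-\frac{4j}{\bar N-k}=1-\frac j{n_k}.
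$$

Thus $t_{k-j}\ge t_k(1-j/n_k)_+$. For integers $n\ge1$, the inequality $1+\alpha/i\ge(1+1/i)^\alpha$ gives

$$
\sum_{j<n}K_j=\prod_{i=1}^{n-1}\Big(1+\frac\alpha i\Big)\ge n^\alpha .
$$

Consequently,

$$
\frac{(Kt)_k}{t_k}\ge\sum_{j\ge0}K_j\Big(1-\frac j{n_k}\Big)_+=\frac1{n_k}\int_0^{n_k}\sum_{j<x}K_j\,dx\ge\frac{n_k^\alpha}p .
$$

It follows that $\mu_k/(2t_k)\ge\varepsilon n_k^\alpha/4=50\,b^{-p}n_k^\alpha$, which exceeds the bound (A.2).

**The bound on $\delta$.** For $0\le j\le N$,

$$
a_{N-j}=\left(\frac{b(\bar N+N)}{(b+j)(\bar N+N-j)}\right)^p\le\Big(\frac{2b}{b+j}\Big)^p .
$$

Therefore

$$
\delta=\varepsilon\sum_{j<N}K_j(a_{N-j}-a_0)\le800\sum_{j\ge0}\frac{K_j}{(b+j)^p}=\frac{800}{\Gamma(p)}\int_0^\infty\Big(\frac x{1-e^{-x}}\Big)^\alpha e^{-bx}\,dx .
$$

We have $x/(1-e^{-x})\le e^x$, and $\Gamma(p)\ge0.88$ on $[1,2]$. Hence

$$
\delta\le\frac{800}{0.88\,(b-1)}\le\frac{1000}b=\frac\gamma{5\beta}. \qquad ∎
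$$

## Appendix B. Proof of Lemma 9

We use Carleman's method [26, Appendix G]. By continuity of the curve, there are $s_0,C_0>0$ with the following property. For each $0<s\le s_0$, the set $\Lambda$ contains points $se^{\pm i\varphi_s}$ with $\varphi_s\in[0,\pi]$ and $|\varphi_s-\theta|\le C_0s^{1/3}$. These points cut the circle of radius $s$ into arcs of angle at most

$$
2\pi-2\theta+2C_0s^{1/3}=\pi p+2C_0s^{1/3}. \tag{B.1}
$$

Let $Q\neq0$ have degree at most $n$, with $Q(0)=0$ and $|Q|\le1$ on $\Lambda$.

**A crude bound.** Write $Q(\lambda)=\xi_0\prod_j(\lambda-\xi_j)$, and put $Q^\sharp(s)=|\xi_0|\prod_j(s-|\xi_j|)$. Since $|Q^\sharp(|\lambda|)|\le|Q(\lambda)|$, we have $|Q^\sharp|\le1$ on $[0,s_0]$. The extremal property of the Chebyshev polynomials gives

$$
|Q(\lambda)|\le|Q^\sharp(-s_0)|\le(3+\sqrt8)^n\le6^n\quad\text{for }|\lambda|\le s_0 . \tag{B.2}
$$

**A differential inequality.** Fix a smooth, convex, nondecreasing function $\chi$ that vanishes on $(-\infty,0]$ and satisfies $x-1\le\chi(x)\le\max(x,0)$. For $t\le\log s_0$, define

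$$
w(t,\varphi)=\chi\big(\log|Q(e^{t+i\varphi})|\big),\qquad I(t)=\Big(\int_0^{2\pi}w^2\,d\varphi\Big)^{1/2}.
$$

The function $w$ is smooth, nonnegative and subharmonic. It vanishes at the points corresponding to $\Lambda$, and for all sufficiently negative $t$.

Wirtinger's inequality on each arc in (B.1) gives $\int w_\varphi^2\,d\varphi\ge V(t)I(t)^2$. Here $V(t)=p^{-2}-C_1e^{t/3}$, with $C_1>0$ independent of $Q$. Wherever $I>0$, we have $(I')^2\le\int w_t^2\,d\varphi$, and therefore

$$
II''+(I')^2=\int(w_t^2+ww_{tt})\,d\varphi\ge(I')^2+\int w_\varphi^2\,d\varphi .
$$

Thus $I''\ge VI$ wherever $I>0$.

**Comparison.** Fix $t_1\le\log s_0$ with $3C_1e^{t_1/3}\le1/2$, and put $\psi(t)=e^{t/p}(1-3C_1e^{t/3})$. On $(-\infty,t_1]$, the function $\psi$ is positive and

$$
\psi''=p^{-2}\psi-C_1\Big(\frac2p+\frac13\Big)e^{t/p+t/3}<V\psi .
$$

Suppose that $I/\psi$ had a positive maximum $\tau$ at a point $t<t_1$. Then $I-\tau\psi$ would have a local maximum there with a positive second derivative, which is impossible. Since $I$ vanishes for very negative $t$, the maximum of $I/\psi$ is attained at $t_1$. Together with (B.2), this gives

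$$
I(t)\le2\sqrt{2\pi}\,n\log6\cdot e^{(t-t_1)/p}\quad\text{for }t\le t_1 .
$$

At $t=t_1-p\log n$, the mean of $w(t,\cdot)$ is therefore at most $2\log6$. The sub-mean-value inequality for $\log|Q(\lambda)/\lambda|$ yields

$$
\log|Q'(0)|\le-t+1+2\log6 .
$$

Hence $|Q'(0)|\le36e^{1-t_1}n^p$. ∎

## Appendix C. The splittings in Table 1

**Cyclic splittings.** Let $B=\mathbf 1$, $A_{ij}=1$ for $j<i$, and $A_{ii}=1/\omega$, with $0<\omega<2$. Then $T$ is the composition of the maps $(1-\omega)I+\omega\operatorname{prox}_{f_i/\omega}$.

Gradient steps of length $\omega/L$ have this form. Conversely, a relaxed projection onto an affine subspace $S$ is such a gradient step for $\frac L2\operatorname{dist}(\cdot,S)^2$. The lower bounds therefore apply to incremental gradient epochs as well.

We have $A+A^\top=\mathbf 1\mathbf 1^\top+(2/\omega-1)I$, so the splitting is definite with $\sigma=1/2$. Given $v$ with $\sum_iv_i=0$, put $s_i=v_1+\dots+v_i$, with indices taken modulo $m$. Then

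$$
v^*Av=\sum_{i=1}^m\overline{(s_i-s_{i-1})}\,s_i+\Big(\frac1\omega-1\Big)\sum_{i=1}^m|s_i-s_{i-1}|^2 .
$$

In terms of the unitary discrete Fourier transform $\hat s$, this equals

$$
\sum_{l=1}^{m-1}\Big[\Big(\frac2\omega-1\Big)\Big(1-\cos\frac{2\pi l}m\Big)-i\sin\frac{2\pi l}m\Big]|\hat s_l|^2 .
$$

The coefficients $\hat s_1,\dots,\hat s_{m-1}$ are arbitrary. Hence $\tan\theta=\frac\omega{2-\omega}\cot\frac\pi m$. For $\omega=1$ this gives $\theta=\pi/2-\pi/m$.

**Averages.** Taking $B=\mathbf 1$ and $A=mI$ gives $T=\frac1m\sum_i\operatorname{prox}_{mf_i}$, with $\sigma=1$ and $\theta=0$.

**Douglas–Rachford and Davis–Yin [27].** Here $B=\mathbf 1$, and the matrices are, respectively,

$$
A=\begin{bmatrix}1&0\\2&1\end{bmatrix},\qquad A=\begin{bmatrix}1&0&0\\1&1&0\\2&1&1\end{bmatrix}.
$$

In the second matrix, the middle step is the gradient step. Assumption (A2) holds with $\sigma=1$ and $\sigma=3/4$, respectively. In both cases $A+A^\top$ is singular.

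**Lifted splittings.** The schemes in [14, Assumption 2.1] with $r=m-1$ include those of Ryu and of Malitsky and Tam. After each function is replaced by its conjugate, they take the form (2.1), up to a damping factor, with

$$
A+A^\top\succeq BB^\top,\qquad \mathbf 1^\top A\mathbf 1=0,\qquad \operatorname{range}B=\mathbf 1^\perp .
$$

They therefore satisfy (A1)–(A3) and are not definite.
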